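\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\lk}{lk}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calR}{\mathcal R}

\begin{document}

\title{An elementary proof of the Normal Subgroup Theorem\\
for $\tilde A_2$-buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short combinatorial proof that a normal subgroup of a cocompact
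lattice of an $\tilde A_2$-building either acts trivially or has finite index.
The proof uses finite projective planes and finite averages, and needs neither
property (T), nor amenability, nor the boundary of the building.
\end{abstract}

\tableofcontents

\section*{Introduction}

A building of type $\tilde A_2$ is a simply connected triangle complex whose
vertex links are incidence graphs of projective planes. All our buildings are
thick and locally finite. The classical ones are attached to groups such as
$\PGL_3$ over a non-archimedean local field, but there are also exotic ones,
which come from no algebraic group. By a \emph{cocompact lattice} of a building
we mean a group acting on it simplicially, with finite stabilizers and finitely
many orbits of simplices. Many exotic buildings have such lattices. Like the
arithmetic ones, these groups have property (T) \cite{CMS,Pansu,Zuk}; unlike
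them, they are not linear \cite{BCL}.

This paper is devoted to a new proof of the Normal Subgroup Theorem of Bader,
Furman and L\'ecureux \cite{BFL}, which covers classical and exotic buildings
alike.

\begin{theorem}\label{mainthm}
Suppose that $X$ is an $\tilde A_2$-building, $\Gamma$ a cocompact lattice of
$X$, and $N$ a normal subgroup of $\Gamma$ which acts non-trivially on $X$. Then
$\Gamma/N$ is finite. In particular, if $\Gamma<\Aut(X)$, then $\Gamma/N$ is
finite for every normal subgroup $N\neq\{1\}$.
\end{theorem}

For lattices in algebraic groups the result goes back to Margulis
\cite{Margulis}, who showed that $\Gamma/N$ is amenable and has property (T).
Amenability comes from a Factor Theorem, which classifies the measurable
equivariant quotients of the boundary. The proof in \cite{BFL} follows this plan.
It constructs measures on spaces of embeddings into $X$, and combines the
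ergodicity of the singular flow of \cite{BCL} with martingale convergence on an
auxiliary ``detecting flow''. L\'ecureux and Witzel \cite{LW} have since removed
the detecting flow and extended the theorem to all irreducible affine buildings
of dimension two. Their proof still goes through property (T), the singular flow
and the Factor Theorem. According to \cite{BFL}, Shalom and Steger announced
Theorem \ref{mainthm} in 2008; their proof is unpublished, and we have not been
able to compare it with ours.

\medskip

Our argument takes place inside the building. A \emph{rhombus} is an ordered
pair of triangles with a common edge, and its \emph{reverse} is the same pair in
the other order. A rhombus can be slid along any straight path which prolongs
its common edge in the direction of increasing types. We call the resulting
rhombi its \emph{descendants}. After an easy reduction to type-rotating groups,
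all that we need to know about $N$ is the following.

\begin{theorem}\label{thm:reversal}
Let $\Gamma<\Aut(X)$ be a type-rotating cocompact lattice and $N\neq\{1\}$ a
normal subgroup. There is an integer $k$ such that every rhombus has two
descendants $s,s'$, each reached in at most $k$ steps, with the reverse of $s'$
in the $N$-orbit of $s$.
\end{theorem}

One such rhombus is found near a vertex of minimal displacement of any
non-trivial element of $N$. A counting argument modulo $\Gamma$ then spreads the
property to all rhombi.

To deduce Theorem \ref{mainthm}, consider a bounded $N$-invariant function on
triangles. Its increment across a rhombus changes sign under reversal, so by
Theorem \ref{thm:reversal} averaging along straight paths causes a definite
amount of cancellation. There are two such averaging operators, one for each
wall of a sector, and they commute. After $n$ rounds of both, all the increments
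are exponentially small in $n$, although we have only averaged over a distance
linear in $n$. This bounds the diameter of $N\backslash X$, and the bound is
explicit (Remark \ref{rem:effective}).

\medskip

Several of the ingredients have a history. The use of perspectivities along a
singular direction is central to \cite{BCL,BFL,LW}, and Proposition
\ref{prop:irreducible} below is a finite substitute for the ergodicity and
transitivity statements used there. Our averaging operators are standard
commuting elements of the affine Hecke algebra. They are closely related to the
transition matrices of Robertson and Steger \cite{RS}, the edge and chamber
operators of Kang and Li \cite{KL}, and the geodesic flows of \cite{LLP}. The
idea of combining exponential estimates along the two walls of a sector comes
from Lafforgue's proof of strong property (T) \cite{Lafforgue}, which was adapted
to exotic buildings in \cite{LSW}. Finally, Lemma \ref{lem:contraction} is a form
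of Doeblin's classical argument for Markov chains, and the passage from
contraction to bounded diameter is in the spirit of Ollivier's Bonnet--Myers
theorem \cite{Ollivier}. No result of these papers is used in the proof.

We do not reprove the Factor Theorem, which our argument bypasses. Nor do we
treat the types $\tilde C_2$ and $\tilde G_2$: we use throughout that every link
is a projective plane.

\medskip
\textbf{Structure of the paper.} Section \ref{sec:buildings} fixes the vocabulary
and explains how rhombi slide. Theorem \ref{thm:reversal} is proved in
\S\ref{sec:dynamics}. In \S\ref{sec:averaging} we introduce the averaging
operators and prove Theorem \ref{mainthm}. The recurring notations are listed at
the end.

\section{Buildings of type $\tilde A_2$}\label{sec:buildings}

This section collects the local geometry needed later. A general reference for
buildings is \cite{AB}.

\subsection{Generalities}

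Let $X$ be an $\tilde A_2$-building. It is a connected simplicial complex of
dimension $2$, whose triangles are called \emph{alcoves}. We use only the
following basic facts.
\begin{itemize}
\item Each vertex has a \emph{type} in $\ZZ/3\ZZ$, and adjacent vertices have
different types. This colouring is unique up to a permutation of the types.
\item There is an integer $q\geq2$ such that the link $\lk(x)$ of every vertex
$x$ is the incidence graph of a projective plane of order $q$. Such a plane has
$q^2+q+1$ points and as many lines, with $q+1$ points on each line and $q+1$ lines
through each point.
\item The complex $X$ contains an \emph{apartment}, that is, a copy of the plane
tiled by equilateral triangles, onto which it retracts by a type-preserving
simplicial map. This is needed only in Lemma \ref{lem:rotating}.
\end{itemize}

We write $d$ for the distance in the $1$-skeleton. We orient every edge, writing
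$x\to y$ when $x,y$ are adjacent and the type of $y$ is that of $x$ plus one. The
boundary of an alcove is then a directed cycle, so there is a directed path of
length at most $2d(x,y)$ from any vertex $x$ to any vertex $y$. An automorphism
either preserves all arrows, in which case it is called \emph{type-rotating}, or
reverses them all.

In $\lk(x)$, we take as \emph{points} the vertices $p$ with $x\to p$, and as
\emph{lines} the vertices $\ell$ with $\ell\to x$. Thus $p\in\ell$ means that
$\{\ell,x,p\}$ is an alcove. The line through two distinct points $p,p'$ is
written $pp'$.

A directed path is \emph{straight} if, for any two consecutive edges
$\ell\to x\to p$ of the path, we have $p\notin\ell$ in $\lk(x)$. A directed path
which is a geodesic for $d$ is straight, since $p\in\ell$ would give a shortcut.

\begin{lemma}\label{lem:geodesic}
Any two vertices $x,y$ are joined by a geodesic of the form
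\[
x=x_m\leftarrow\dots\leftarrow x_1\leftarrow x_0=y_0\to y_1\to\dots\to y_n=y,
\qquad m,n\geq0 .
\]
\end{lemma}

\begin{proof}
Start with any geodesic. If it contains $\ell\to v\leftarrow\ell'$, then
$\ell,\ell'$ are distinct lines of $\lk(v)$, and their common point $p$ satisfies
$\ell\leftarrow p\to\ell'$. Replace $v$ by $p$. Each replacement moves a backward
arrow one step closer to the start of the path, so the process ends, and it ends
with a geodesic of the required form.
\end{proof}

The next lemma serves only to dispose of automorphisms which reverse the arrows.

\begin{lemma}\label{lem:rotating}
Let $\Gamma<\Aut(X)$ be a cocompact lattice. Every normal subgroup $N\neq\{1\}$
of $\Gamma$ contains a non-trivial type-rotating element.
\end{lemma}

\begin{proof}
Otherwise $N=\{1,g\}$, where $g$ reverses the arrows and is central in $\Gamma$.
The function $x\mapsto d(x,gx)$ is then $\Gamma$-invariant, hence bounded. Let
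$\vec d(x,y)$ be the least length of a directed path from $x$ to $y$. It
satisfies the triangle inequality, $\vec d\leq2d$, and
$\vec d(gx,gy)=\vec d(y,x)$. So $\vec d(y,x)-\vec d(x,y)$ is bounded.

Now take a path $x_0\to\dots\to x_n$ along a line of the tiling of an apartment
$\Sigma$. The arrows of $\Sigma$ are translates of three unit vectors at mutual
angles $2\pi/3$, so each of them advances by at most $1/2$ in the direction from
$x_n$ to $x_0$. A directed path from $x_n$ to $x_0$ in $\Sigma$ therefore has
length at least $2n$, and by retraction the same holds in $X$. Hence
$\vec d(x_n,x_0)-\vec d(x_0,x_n)\geq n$ for all $n$, a contradiction.
\end{proof}

\subsection{Perspectivities and rhombi}

A \emph{marked alcove} is an alcove written as a triple $(x,y,z)$ with
$x\to y\to z\to x$. Its \emph{base} is the edge $x\to y$. Let $\calA$ be the set
of marked alcoves, and $\calA(e)$ the set of the $q+1$ marked alcoves with base
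$e$.

Seen in $\lk(y)$, the set $\calA(\ell\to y)$ consists of the points of the line
$\ell$, and $\calA(y\to b)$ of the lines through the point $b$. If
$\ell\to y\to b$ is straight, we therefore have a bijection
\[
\calA(\ell\to y)\longrightarrow\calA(y\to b),\qquad
(\ell,y,p)\longmapsto(y,b,bp),
\]
called a \emph{perspectivity}. By composition, a straight path with first edge
$e$ and last edge $f$ defines a bijection $\calA(e)\to\calA(f)$.

\begin{definition}
A \emph{rhombus} is an ordered pair $r=(c,c')$ of distinct marked alcoves with
the same base $\ell\to y$. Its \emph{reverse} is $\bar r=(c',c)$. Its
\emph{successors} are its images under the $q^2$ perspectivities given by the
straight paths $\ell\to y\to b$, and $r$ is a \emph{predecessor} of each of them.
A \emph{descendant of depth $j\geq 0$} of $r$ is a rhombus obtained from $r$ by
passing $j$ times to a successor.
\end{definition}

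Let $\calR$ be the directed graph whose vertices are the rhombi, with an arc from
each rhombus to each of its successors. Reversal is an automorphism of $\calR$,
and it commutes with the action of the type-rotating automorphisms of $X$.

A rhombus whose base ends at $y$ amounts to a pair $(p_1,p_2)$ of distinct points
of $\lk(y)$. A rhombus whose base starts at $y$ amounts to a pair $(m_1,m_2)$ of
distinct lines of $\lk(y)$. The latter is a successor of the former when
$m_1=bp_1$ and $m_2=bp_2$ for some point $b\notin p_1p_2$, which is equivalent to
\begin{equation}\label{eq:successor}
p_1\in m_1,\qquad p_2\in m_2,\qquad p_1\notin m_2,\qquad p_2\notin m_1 .
\end{equation}
This condition is self-dual, so every rhombus also has exactly $q^2$
predecessors.

\begin{lemma}\label{lem:merge}
Let $(p_1,p_2)$ and $(p'_1,p'_2)$ be rhombi whose bases end at $y$. Suppose that
the lines $\ell=p_1p_2$ and $\ell'=p'_1p'_2$ are distinct, and let $w$ be their
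common point. If, for each $i\in\{1,2\}$, either both or neither of $p_i,p'_i$
equal $w$, then the two rhombi have a common successor.
\end{lemma}

\begin{proof}
If $p_i,p'_i\neq w$, put $m_i=p_ip'_i$. If $p_i=p'_i=w$, let $m_i$ be a line
through $w$ other than $\ell$ and $\ell'$. In both cases $m_i$ meets $\ell$ only
in $p_i$, and $\ell'$ only in $p'_i$. By \eqref{eq:successor}, $(m_1,m_2)$ is a
successor of both rhombi.
\end{proof}

\section{Dynamics on rhombi}\label{sec:dynamics}

Here we prove Theorem \ref{thm:reversal}. We first show that every rhombus can be
slid into any given $\Gamma$-orbit, and then exhibit one rhombus with the
required property.

\begin{convention}
From now on, except in the final proof of Theorem \ref{mainthm},
$\Gamma<\Aut(X)$ is a type-rotating cocompact lattice and $N\neq\{1\}$ is a
normal subgroup of $\Gamma$. The number of $\Gamma$-orbits of rhombi, which is
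finite, is denoted by $\nu$.
\end{convention}

\subsection{Irreducibility}

\begin{lemma}\label{lem:connected}
The undirected graph underlying $\calR$ is connected.
\end{lemma}

\begin{proof}
Consider the rhombi whose base ends at a given vertex $y$. By Lemma
\ref{lem:merge}, $(p,p')$ and $(p,p'')$ lie in the same component when $p,p',p''$
are not collinear. They also do when these points are collinear, as we see by
passing through $(p,t)$ with $t$ off their line. So we may change the second
point without leaving the component, and likewise the first. The chain
$(p_1,p_2)$, $(p_1,t)$, $(p'_1,t)$, $(p'_1,p'_2)$, with $t\neq p_1,p'_1$, now
shows that all these rhombi lie in a single component $K_y$.

A rhombus with base $x\to y$ lies in $K_y$ and has a predecessor in $K_x$. Hence
$K_x=K_y$ for adjacent vertices, and the lemma follows since $X$ is connected.
\end{proof}

The next proof is the usual one that a finite connected Eulerian digraph is
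strongly connected, with weights to account for the stabilizers.

\begin{proposition}\label{prop:irreducible}
Let $r_0$ be a rhombus. Every rhombus has a descendant of depth less than $\nu$
in the orbit $\Gamma r_0$.
\end{proposition}

\begin{proof}
If $Z$ is a $\Gamma$-set with finite stabilizers and finitely many orbits, define
its \emph{mass} as the sum of $1/|\Gamma_z|$ over representatives $z$ of the
orbits. If $Z'\to Z$ is an equivariant map all of whose fibers have $j$ elements,
then the mass of $Z'$ is $j$ times that of $Z$. This is the orbit-stabilizer
formula for the action of $\Gamma_z$ on the fiber over $z$.

Let $B$ be the set of rhombi having a descendant in $\Gamma r_0$. It is non-empty
and $\Gamma$-invariant, and every arc of $\calR$ which ends in $B$ starts in $B$.
Each rhombus has $q^2$ predecessors and $q^2$ successors, so the set of arcs
ending in $B$ and the set of arcs starting in $B$ both have $q^2$ times the mass
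of $B$. The first set is contained in the second, hence they are equal. Thus $B$
is a union of components, and by Lemma \ref{lem:connected} it contains every
rhombus.

Finally, a shortest directed path in $\calR$ from a given rhombus to $\Gamma r_0$
meets each orbit at most once, since otherwise we could shorten it by translating
its final part. Its length is therefore less than $\nu$.
\end{proof}

\subsection{Reversing a rhombus}

For $g\in\Aut(X)$, let $|g|$ be the minimum of $d(x,gx)$ over all vertices $x$.

\begin{lemma}\label{lem:fork}
Let $g\neq1$ be a type-rotating automorphism. There are two straight paths with
the same first edge, each with at most $|g|+1$ edges, whose last edges $f,f'$
have the following property: $gf$ and $f'$ are distinct and end at the same
vertex.
\end{lemma}

\begin{proof}
Suppose first that $|g|=0$. A directed path from a vertex moved by $g$ to a
vertex fixed by $g$ contains an edge $a\to x$ with $ga\neq a$ and $gx=x$. Take
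both paths to consist of this edge alone.

Suppose now that $|g|\geq1$. Choose $x$ with $d(x,gx)=|g|$, and join $x$ to
$y=gx$ by a geodesic as in Lemma \ref{lem:geodesic}, so that $m+n=|g|$. Let $a$
be a line of $\lk(x_0)$ which contains neither $x_1$ (if $m\geq1$) nor $y_1$ (if
$n\geq1$). There are at least $(q^2+q+1)-(2q+1)\geq2$ such lines. The paths
\[
a\to x_0\to\dots\to x_m=x\qquad\text{and}\qquad a\to y_0\to\dots\to y_n=gx
\]
are straight and have the same first edge. With the notation $x_{-1}=y_{-1}=a$,
it remains to ensure that $gx_{m-1}\neq y_{n-1}$. If $m,n\geq1$, this holds
because $d(x_{m-1},y_{n-1})\leq m+n-2<|g|$. Otherwise exactly one of $m,n$ is
zero, and the condition excludes at most one choice of $a$.
\end{proof}

\begin{proposition}\label{prop:onerhombus}
Let $g\neq1$ be a type-rotating automorphism. Some rhombus $r_0$ has two
descendants $s,s'$ of depth at most $|g|+1$ such that $gs=\overline{s'}$.
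\end{proposition}

\begin{proof}
Take the two paths of Lemma \ref{lem:fork}, and call $e$ their first edge. Let
$\alpha:\calA(e)\to\calA(gf)$ be the bijection defined by the first path,
followed by $g$. Let $\beta:\calA(e)\to\calA(f')$ be the bijection defined by the
second path. For every rhombus $r$ with base $e$, the rhombi $\alpha(r)$ and
$\beta(\bar r)$ are descendants of depth at most $|g|$ of $gr$ and $\bar r$
respectively.

In the link of the common endpoint of $gf$ and $f'$, the sets $\calA(gf)$ and
$\calA(f')$ are the point sets of two distinct lines. Let $w$ be their common
point, and put $c=\alpha^{-1}(w)$ and $c'=\beta^{-1}(w)$.
\begin{itemize}
\item If $c\neq c'$, take $r_0=(c,c')$. Then $\alpha(r_0)=(w,\alpha(c'))$ and
$\beta(\bar r_0)=(w,\beta(c))$.
\item If $c=c'$, form $r_0$ from two of the $q\geq2$ other elements of
$\calA(e)$. Then $w$ occurs neither in $\alpha(r_0)$ nor in $\beta(\bar r_0)$.
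\end{itemize}
In both cases Lemma \ref{lem:merge} gives a common successor $t$ of $\alpha(r_0)$
and $\beta(\bar r_0)$. It is a descendant of depth at most $|g|+1$ of both $gr_0$
and $\bar r_0$. Take $s=g^{-1}t$ and $s'=\bar t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reversal}]
Choose $g\in N\setminus\{1\}$, let $r_0,s,s'$ be as in Proposition
\ref{prop:onerhombus}, and put
\begin{equation}\label{eq:k}
k=\nu+|g| .
\end{equation}
By Proposition \ref{prop:irreducible}, any rhombus $r$ has a descendant
$\gamma r_0$ of depth at most $\nu-1$, with $\gamma\in\Gamma$. Then $\gamma s$
and $\gamma s'$ are descendants of $r$ of depth at most $k$, and the element
$\gamma g\gamma^{-1}$ of $N$ sends the first to the reverse of the second.
\end{proof}

\section{Averaging operators}\label{sec:averaging}

We now turn Theorem \ref{thm:reversal} into an estimate on $N$-invariant
functions, and this estimate into a bound on the diameter of $N\backslash X$. The
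integer $k$ is the one given by \eqref{eq:k}.

\subsection{Two commuting operators}

For a real function $F$ on $\calA$ and $i\in\{1,2,3\}$, let $S_iF(c)$ be the
average of $F$ over the $q$ marked alcoves which differ from $c$ exactly in the
$i$-th coordinate. Let $\rho F(x,y,z)=F(y,z,x)$. From the definitions, $\rho^3=1$
and $\rho S_i=S_{i+1}\rho$, with indices modulo $3$. Define
\[
R=S_1\rho^{-1},\qquad T_+=R^2=S_1S_3\rho,\qquad
T_-=(S_1\rho)^2=S_1S_2\rho^{-1}.
\]
All these operators are averages, and they commute with $\Gamma$. In particular
they preserve the set of $N$-invariant functions with values in $[0,1]$.

By definition, $T_+F(\ell,y,p)$ is the average of $F(y,b,m)$ over the lines
$m\neq\ell$ through $p$ in $\lk(y)$ and the points $b\neq p$ of $m$. Each point
$b\notin\ell$ occurs exactly once, so $T_+$ is the average over perspectivities:
\begin{equation}\label{eq:T}
T_+F(\ell,y,p)=\frac1{q^2}\sum_{b\notin\ell}F(y,b,bp).
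\end{equation}

\begin{remark}\label{rem:duality}
Changing the sign of all types reverses the arrows, and the map
$(x,y,z)\mapsto(x,z,y)$ identifies the old marked alcoves with the new ones. This
identification fixes $S_1$, and exchanges $S_2$ with $S_3$ and $\rho$ with
$\rho^{-1}$. Hence it exchanges $T_+$ with $T_-$. The group $\Gamma$ remains
type-rotating. The numbers $\nu$ and $k$ do not change, because a rhombus is just
an ordered pair of distinct alcoves with a common edge.
\end{remark}

\begin{lemma}\label{lem:commute}
The operators $T_+$ and $T_-$ commute.
\end{lemma}

\begin{proof}
We have $T_+T_-=S_1S_3S_2S_3$ and $T_-T_+=S_1S_2S_3S_2$, so it suffices to check
the braid relation $S_2S_3S_2=S_3S_2S_3$. A marked alcove $(x,p,\ell)$ is a flag
$p\in\ell$ of $\lk(x)$. Changing the point, then the line, then the point, we
reach exactly the flags $(p',\ell')$ with $p\notin\ell'$ and $p'\notin\ell$. Each
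is reached once, as the intermediate point must be $\ell\cap\ell'$. So
$S_2S_3S_2$ is the average over these flags. The description is self-dual, and
therefore applies to $S_3S_2S_3$ too.
\end{proof}

\subsection{Contraction of increments}

For a bounded function $F$ on $\calA$, let $\omega_i(F)$ be the supremum of
$|F(c)-F(c')|$ over the pairs $c,c'$ which differ only in the $i$-th coordinate.
Put
\[
P_\pm=\Bigl(\frac{1+T_\pm}{2}\Bigr)^k,\qquad \theta=1-(2q^2)^{-k}<1 .
\]
We use $(1+T_\pm)/2$ rather than $T_\pm$ because the two descendants in Theorem
\ref{thm:reversal} may have different depths.

\begin{lemma}\label{lem:contraction}
If $F$ is bounded and $N$-invariant, then
\[
\omega_3(P_+F)\leq\theta\,\omega_3(F)\qquad\text{and}\qquad
\omega_2(P_-F)\leq\theta\,\omega_2(F).
\]
\end{lemma}

\begin{proof}
By Remark \ref{rem:duality} it is enough to prove the first inequality. For a
rhombus $r=(c,c')$, put $DF(r)=F(c)-F(c')$. The function $DF$ is $N$-invariant
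and $DF(\bar r)=-DF(r)$. In particular $\omega_3(F)=\sup_rDF(r)$.

Consider the random walk on $\calR$ which stays in place with probability $1/2$
and moves to each successor with probability $1/(2q^2)$. By \eqref{eq:T},
$D(P_+F)(r)$ is the expected value of $DF$ after $k$ steps of this walk, started
at $r$. Each descendant of $r$ of depth at most $k$ is the position at time $k$
with probability at least $(2q^2)^{-k}$. By Theorem \ref{thm:reversal}, two of
these descendants satisfy $DF(s)=-DF(s')$, so $DF\leq0$ at one of them. Bounding
$DF$ by $\omega_3(F)$ at all other positions, we get
$D(P_+F)(r)\leq\theta\,\omega_3(F)$. Now take the supremum over $r$.
\end{proof}

\begin{proposition}\label{prop:smoothing}
Let $F:\calA\to[0,1]$ be $N$-invariant, let $n\geq1$, and put $H=(P_+P_-)^nF$.
Then $\omega_i(H)\leq3\theta^n$ for $i=1,2,3$.
\end{proposition}

\begin{proof}
The operator $P_+$ commutes with $P_-$ by Lemma \ref{lem:commute}, and with $R$
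because it is a polynomial in $R$. Hence
\[
H=P_+^n(P_-^nF),\qquad H=P_-^n(P_+^nF),\qquad RH=P_+^n(RP_-^nF).
\]
The three functions in parentheses are $N$-invariant with values in $[0,1]$. By
Lemma \ref{lem:contraction}, each of $\omega_3(H)$, $\omega_2(H)$ and
$\omega_3(RH)$ is at most $\theta^n$.

It remains to bound $\omega_1(H)$. Since $S_2=\rho R$, we have
$S_2H(x,y,z)=RH(y,z,x)$, so that $\omega_1(S_2H)=\omega_3(RH)$. Moreover
$|H-S_2H|\leq\omega_2(H)$ everywhere. Therefore
\[
\omega_1(H)\leq\omega_3(RH)+2\,\omega_2(H)\leq3\theta^n.\qedhere
\]
\end{proof}

\subsection{Conclusion}

Since $\theta<1$, we can fix an integer $n\geq1$ such that
\begin{equation}\label{eq:n}
9(4kn+1)\,\theta^n<1 .
\end{equation}

\begin{proposition}\label{prop:diameter}
Let $o$ be a vertex. Every vertex of $X$ is at distance at most $4kn+1$ from the
orbit $No$. In particular $N$ has finitely many orbits of vertices.
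\end{proposition}

\begin{proof}
Put $\delta(x)=d(x,No)$. Let $F(x,y,z)$ be $1$ if $\delta(x)\leq2kn$ and $0$
otherwise, and let $H=(P_+P_-)^nF$. The value $T_\pm F(c)$ is an average over
marked alcoves whose first vertex is adjacent to that of $c$. As $(P_+P_-)^n$ is
a convex combination of products of at most $2kn$ operators $T_\pm$, we get
\begin{equation}\label{eq:values}
H(x,y,z)=1\ \text{ if }x=o,\qquad H(x,y,z)=0\ \text{ if }\delta(x)>4kn .
\end{equation}

Suppose that $\delta$ takes a value greater than $4kn+1$. Translating by an
element of $N$ a shortest path from $No$ to such a vertex, we find a path
$o=v_0,v_1,\dots,v_L$ with $\delta(v_L)=L=4kn+2$. For $1\leq j\leq L$, choose an
alcove $t_j$ containing $v_{j-1}$ and $v_j$. For $j<L$, the alcoves $t_j$ and
$t_{j+1}$ are two flags of $\lk(v_j)$, so we can pass from one to the other in at
most three steps, each changing a single vertex. This gives a chain of alcoves
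from $t_1$ to $t_L$ with at most $3(4kn+1)$ steps.

Mark each alcove of the chain by putting first its vertex of the same type as
$o$. Consecutive marked alcoves then differ in a single coordinate. The first
vertex of $t_1$ is $o$, and the first vertex of $t_L$ is at distance at most $1$
from $v_L$. By \eqref{eq:values}, $H$ goes from $1$ to $0$ along the chain. By
Proposition \ref{prop:smoothing}, it changes by at most $3\theta^n$ at each step.
Hence $1\leq9(4kn+1)\theta^n$, which contradicts \eqref{eq:n}.

The last assertion follows because balls in $X$ are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\Gamma$ be any cocompact lattice of $X$, and $N$ a normal subgroup acting
non-trivially. Let $\Gamma_0$ and $N_0$ be the groups of type-rotating elements
in the images of $\Gamma$ and $N$ in $\Aut(X)$. The group $\Gamma_0$ has index at
most $2$ in the image of $\Gamma$, so it is a cocompact lattice. Its normal
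subgroup $N_0$ is non-trivial by Lemma \ref{lem:rotating}. By Proposition
\ref{prop:diameter}, $N_0$ has finitely many orbits of vertices, and hence so
does $N$. For a vertex $o$, the set $N\backslash\Gamma/\Gamma_o$ is therefore
finite. Since $\Gamma_o$ is finite, so is $\Gamma/N$.
\end{proof}

\begin{remark}\label{rem:effective}
Put $K=(2q^2)^k$, so that $K\geq8k$. Then $n=K^2$ satisfies \eqref{eq:n}, because
$9(4kn+1)\theta^n\leq9(K^3/2+1)e^{-K}<1$ for $K\geq8$. So, if $\Gamma<\Aut(X)$ is
a type-rotating cocompact lattice and $N$ is the normal closure of an element
$g\neq1$, the set of vertices of $X$ modulo $N$ has diameter at most
\[
4k(2q^2)^{2k}+1,\qquad\text{where }k=\nu+|g| .
\]
\end{remark}

\section*{List of notations}

\begin{tabular}{ll}
$X$, $q$, $d$ & the building, the order of its links, the distance in its
$1$-skeleton\\
$x\to y$ & an edge along which the type increases by one\\
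$\calA$, $\calA(e)$ & the marked alcoves, and those with base $e$\\
$\calR$, $\bar r$ & the directed graph of rhombi, the reverse of a rhombus $r$\\
$\nu$ & the number of $\Gamma$-orbits of rhombi\\
$|g|$ & the minimal displacement of a vertex by $g$\\
$k$, $\theta$ & the constants $\nu+|g|$ and $1-(2q^2)^{-k}$\\
$S_i$, $\rho$ & the average over changes of the $i$-th vertex, the rotation\\
$R$, $T_+$, $T_-$ & the operators $S_1\rho^{-1}$, $R^2$ and $(S_1\rho)^2$\\
$P_\pm$ & the operators $((1+T_\pm)/2)^k$\\
$\omega_i(F)$ & the supremum of the increments of $F$ in the $i$-th coordinate
\end{tabular}

\end{document}
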